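\documentclass{amsart}
\usepackage{amssymb}
\newcommand\RR{\mathbb R}
\newcommand\CC{\mathbb C}
\newcommand\ZZ{\mathbb Z}
\newcommand\OO{\mathcal O}
\newcommand\cA{\mathcal A}
\newcommand\pa{\partial}
\newcommand\Iso{\operatorname{Iso}}
\newcommand\tr{\operatorname{tr}}
\newcommand\cp{\operatorname{cap}}
\newcommand\re{\operatorname{Re}}
\newcommand\HS{\mathrm{HS}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Regularity and rigidity of isophasal obstacles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hassell and Zelditch proved that the smooth simply connected planar obstacles with a given scattering phase form a $C^\infty$ compact set. We allow arbitrary compact obstacles. We show that the scattering phase detects whether an obstacle is connected and, if so, whether its boundary is a Weil--Petersson, $H^\sigma$ ($\sigma>3/2$), smooth or analytic Jordan curve. In each case the isophasal class is compact in the corresponding topology, with no loss of derivatives.

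For symmetric obstacles we go beyond compactness. Connected obstacles with an axis of symmetry admit no nontrivial isophasal deformations through such obstacles. The scattering phase is injective on an explicit class of smooth obstacles with two axes of symmetry, which contains a neighbourhood of each noncircular ellipse among the obstacles with these symmetries. Neither result assumes analyticity, convexity or genericity.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{The isophasal problem}
Kac \cite{Kac} asked how much of a bounded planar domain is encoded in its Dirichlet eigenvalues. Outside an obstacle the spectrum is continuous, and the role of the eigenvalue counting function passes to the scattering phase
\[
s(\lambda)=-i\log\det S(\lambda),\qquad \lambda>0,
\]
where $S(\lambda)$ is the scattering matrix of the exterior Dirichlet Laplacian. Obstacles with the same function $\det S$ are called \emph{isophasal}. Congruent obstacles are isophasal, and one would like to know how far the converse holds.

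Hassell and Zelditch \cite{HZ} showed that, among smooth simply connected obstacles, an isophasal class is sequentially compact in $C^\infty$ modulo Euclidean motions. This is the exterior counterpart of a theorem of Osgood, Phillips and Sarnak \cite{OPS}. The proof combines a surgery formula for the determinant of the Laplacian with the heat invariants, and so needs every obstacle in the class to be smooth from the outset.

Zelditch \cite{Z2} later obtained uniqueness in a class of obstacles made of two analytic components which are mirror images of each other. Christiansen and Datchev \cite{CD} found a complete low energy expansion of $s(\lambda)$ for any nonpolar compact set; its first term gives the logarithmic capacity.

\subsection{Compactness without smoothness}
In this paper an \emph{obstacle} is any nonpolar compact set $\OO\subset\RR^2=\CC$ with connected complement $\Omega$. Obstacles which differ by a polar set have the same Laplacian, and we identify them. An obstacle is \emph{connected} if it has a connected representative, which we then use.

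Our first result, Theorem~\ref{compact}, concerns the isophasal class of a connected obstacle $\OO$, taken among all obstacles. Every member of the class is connected, and the exterior conformal maps form a compact set for locally uniform convergence. If $\pa\OO$ is a Jordan curve of class $H^\sigma$, $\sigma>3/2$, then so is every boundary in the class, and the class is compact in the $H^\sigma$ norm itself. There are corresponding statements for analytic curves and, at the endpoint $\sigma=3/2$, for Weil--Petersson curves.

In particular, any obstacle isophasal with a smooth Jordan domain is a smooth Jordan domain, and letting $\sigma\to\infty$ recovers the theorem of \cite{HZ}. A related interior result is due to Zhou \cite{Zh}: among smooth strictly convex domains, isospectrality preserves analyticity.

\subsection{Rigidity and uniqueness}
Compactness leaves room for continuous isophasal families. Theorem~\ref{rigid} excludes them among connected obstacles with an axis of symmetry, whatever their regularity. It may be compared with the theorem of De Simoi, Kaloshin and Wei \cite{DKW} on length spectral rigidity of symmetric convex domains close to a disc.

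Theorem~\ref{unique} shows that the scattering phase distinguishes any two obstacles $\{r\le\varrho(\theta)\}$ with $\varrho$ smooth, positive, even, $\pi$-periodic and nonincreasing on $[0,\pi/2]$. The symmetries are those of Zelditch's interior uniqueness theorem \cite{Z1}, but here the boundary need not be analytic.

We do not prove that a general isophasal class is finite, or a single congruence class. In Theorems~\ref{rigid} and~\ref{unique} all the obstacles being compared are assumed symmetric.

\subsection{Determinants}
In place of the heat invariants we use a sequence of finite determinants formed from the Grunsky matrix of the obstacle. They are defined in section~\ref{grunsky}, and in section~\ref{invariance} we show that all of them can be read off from the scattering phase. The rate at which they converge measures the regularity of the boundary, much as the spectral gaps of Hill's operator measure that of the potential \cite{MO}.

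Several ingredients come from earlier work. Christiansen and Hislop \cite{CH} related the $m$th sheet of the logarithmic plane to $\det(mS-(m-1)I)$; see also \cite{C1,C2}. Lemma~\ref{sheets} builds on this idea. The positivity of the scattering amplitude at imaginary frequency goes back to Lax and Phillips \cite{LP}. Faber polynomials and Grunsky coefficients were used to compute polarization tensors by Choi, Kim and Lim \cite{CKL}, and truncated Grunsky determinants occur in the work of Johansson and Viklund \cite{JV} on the Coulomb gas. Connectedness is detected through the equality case of Suita's conjecture, proved by Guan and Zhou \cite{GZ}.

\section{The Grunsky determinants}\label{grunsky}

Let $\OO$ be a connected obstacle. After a dilation and a translation, $\cp\OO=1$ and $\Omega$ is the image of $\{|w|>1\}$ under a conformal map
\[
\psi(w)=w+\sum_{k\ge1}b_kw^{-k}.
\]
We recall some classical facts; see \cite{Po}. The set $\Sigma_0$ of such maps is compact under locally uniform convergence, and the corresponding obstacles lie in $\{|z|\le2\}$. The Grunsky coefficients $c_{jk}=c_{kj}$ are defined by
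\begin{equation}\label{Q}
\frac{\psi(w)-\psi(v)}{w-v}=1-\sum_{j,k\ge1}b_{j+k-1}w^{-j}v^{-k}
=\exp\Big(-\sum_{j,k\ge1}c_{jk}w^{-j}v^{-k}\Big).
\end{equation}
Thus $c_{1k}=b_k$, and $c_{jk}-b_{j+k-1}$ is a polynomial in $b_1,\dots,b_{j+k-2}$. The Faber polynomial $F_j$ is monic of degree $j$, depends only on $b_1,\dots,b_{j-1}$, and satisfies
\begin{equation}\label{faber}
F_j(\psi(w))=w^j+j\sum_{k\ge1}c_{jk}w^{-k}.
\end{equation}

The Grunsky matrix $B=(\sqrt{jk}\,c_{jk})$ is a contraction on $\ell^2$, and $\|B\|<1$ exactly when $\pa\OO$ is a quasicircle. The boundary is a \emph{Weil--Petersson curve} exactly when $\|B\|<1$ and $B$ is Hilbert--Schmidt \cite{Sh,TT}. Its Loewner energy is then $-12\log\det(I-B^*B)$ \cite{TT,Wa}.

\begin{defn}
For $m\ge0$ put $p=\lceil m/2\rceil$ and $q=\lfloor m/2\rfloor$, and let $B_{p\times q}$ be the upper left $p\times q$ block of $B$. The $m$th \emph{Grunsky determinant} is
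\[
\Gamma_m=\det G_m,\qquad
G_m=\begin{pmatrix}I_p&B_{p\times q}\\ B_{p\times q}^*&I_q\end{pmatrix}.
\]
In particular $\Gamma_0=\Gamma_1=1$, and $\Gamma_{2n}=\det(I-B_n^*B_n)$, where $B_n=B_{n\times n}$.
\end{defn}

\begin{thm}\label{inv}
Let $\OO$ be a connected obstacle of capacity one. Every obstacle isophasal with $\OO$ is connected, has capacity one, and has the same Grunsky determinants as $\OO$.
\end{thm}

\begin{rem}
For a smooth obstacle of perimeter $L$, the surgery formula of \cite{HZ} expresses the product of the interior and exterior determinants as a constant times $L/\det{}'R$, where $R$ is the Neumann jump operator. By \cite{TT,Wa} this is a constant times $\det(I-B^*B)=\lim\Gamma_{2n}$. So the $\Gamma_m$ are finite sections of the determinant in the surgery formula, and they make sense for every connected obstacle. We shall not use this remark.
\end{rem}

\section{Proof of the invariance theorem}\label{invariance}

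There are three steps. By analytic continuation we recover from $\det S$ a determinant depending on an extra parameter $t$. The low energy limits of its Taylor coefficients in $t$ are Gram determinants of harmonic polynomials. Finally we compute these Gram determinants. Unless stated otherwise, $\OO$ is an arbitrary obstacle in this section. We write $\Delta=\pa_1^2+\pa_2^2$.

\subsection{Continuation to the logarithmic plane}
Let $X$ be the space of distributions in $H^{-1}(\RR^2)$ supported in $\OO$. Its antidual is $X'=H^1(\RR^2)/H^1_0(\Omega)$. A function in $H^1_{\rm loc}$ defines an element of $X'$ after being cut off far from $\OO$.

For $\kappa$ on the Riemann surface of the logarithm, let $V(\kappa),J(\kappa):X\to X'$ be convolution with
\[
\frac1{2\pi}K_0(\kappa|x|)\quad\text{and}\quad\frac1{2\pi}I_0(\kappa|x|),
\]
where $K_0$ and $I_n$ denote the modified Bessel functions. The operator $J(\kappa)$ is of trace class, $V(1)$ is the Riesz isomorphism, and $V(\kappa)-V(1)$ is compact. Hence $R(\kappa)=V(\kappa)^{-1}$ is meromorphic. For smooth $\OO$ it is the Neumann jump operator of $\kappa^2-\Delta$.

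For $\kappa>0$ there are no poles, and $E_\kappa(f,g)=\langle R(\kappa)f,g\rangle$ is a Hermitian form with
\begin{equation}\label{min}
E_\kappa(f):=E_\kappa(f,f)=\min\Big\{\int_{\RR^2}|\nabla u|^2+\kappa^2|u|^2:\ u\in H^1,\ u=f\text{ in }X'\Big\}.
\end{equation}
The minimizer $u$ is the potential of $R(\kappa)f$. If $\Delta g=\kappa^2g$ on $\RR^2$, Green's formula gives
\begin{equation}\label{wronsk}
E_\kappa(f,g)=\oint\big(u\,\pa_\nu\bar g-\bar g\,\pa_\nu u\big),
\end{equation}
where the integral is over a circle enclosing $\OO$. Define
\[
D(\kappa,t)=\det\big(I+tR(\kappa)J(\kappa)\big).
\]

\begin{lemma}\label{sheets}
Two obstacles are isophasal if and only if they have the same function $D$.
\end{lemma}

\begin{proof}
Let $\kappa=e^{-i\pi/2}\lambda$, with $\lambda>0$, be a regular point of $R$. The scattered wave produced by $e^{i\lambda x\cdot\omega}$ is minus the outgoing potential of $R(\kappa)e^{i\lambda x\cdot\omega}$. Taking its far field shows that $S(\lambda)-I$ has kernel
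\[
\frac1{4\pi i}\big\langle R(\kappa)e^{i\lambda x\cdot\omega},e^{i\lambda x\cdot\omega'}\big\rangle,\qquad \omega,\omega'\in S^1.
\]
Since $\int_{S^1}e^{i\lambda(x-y)\cdot\omega}d\omega=2\pi I_0(\kappa|x-y|)$, cyclicity of the determinant gives
\begin{equation}\label{detS}
\det S(\lambda)=D(\kappa,-i\pi).
\end{equation}
So $D$ determines $\det S$.

Conversely, \eqref{detS} determines the meromorphic function $D(\cdot,-i\pi)$ on all sheets. The identity $K_0(e^{im\pi}z)=K_0(z)-im\pi I_0(z)$ gives, for $m\ge1$,
\[
D(\kappa,-im\pi)=\det\big(V(\kappa)^{-1}V(e^{im\pi}\kappa)\big)=\prod_{j=0}^{m-1}D(e^{ij\pi}\kappa,-i\pi).
\]
Fix $\kappa>0$. The difference of the functions $D(\kappa,\cdot)$ of two isophasal obstacles therefore vanishes at $-im\pi$ for all $m\ge1$. It is entire, and it is bounded by $e^{o(|t|)}$ because $RJ$ is of trace class. By Jensen's formula, a nonzero function with this bound has $o(r)$ zeros in $|t|\le r$. Hence the difference is zero.
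\end{proof}

\subsection{Asymptotics as $\kappa$ tends to zero}
Let $\kappa>0$ and $e_n=I_{|n|}(\kappa r)e^{in\theta}$. The addition formula for $I_0$ reads
\[
J(\kappa)=\frac1{2\pi}\sum_{n\in\ZZ}(-1)^n\langle\,\cdot\,,e_n\rangle e_n.
\]
Therefore
\begin{equation}\label{DM}
D(\kappa,t)=\det(I+t\Pi M),\qquad M_{jk}=\frac1{2\pi}E_\kappa(e_k,e_j),\quad \Pi_{jk}=(-1)^j\delta_{jk}.
\end{equation}
The matrix $M$ is nonnegative.

Put $h_n=z^n$ and $h_{-n}=\bar z^n$ for $n\ge0$. Then
\[
e_n=\frac{(\kappa/2)^{|n|}}{|n|!}\,h_n\sum_{l\ge0}\frac{|n|!\,(\kappa r/2)^{2l}}{l!\,(|n|+l)!}.
\]
For $\kappa\le1$, \eqref{min} bounds $E_\kappa(f)$ by a constant times the square of the $C^1$ norm of $f$ on an open disc containing $\OO$. So, with $C$ depending only on that disc,
\begin{equation}\label{Mbound}
0\le M_{nn}\le C\,\frac{(C\kappa)^{2|n|}}{(|n|!)^2},\qquad 0<\kappa\le1 .
\end{equation}

As $\kappa\downarrow0$, the forms $E_\kappa$ decrease to a nonnegative form $E_0$, the infimum of $\int|\nabla u|^2$ over the functions in \eqref{min}. Let $\tau_m$ be the Gram determinant, with respect to $E_0$, of the first $m$ functions in the list $z,\bar z,z^2,\bar z^2,\dots$.

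\begin{lemma}\label{low}
The function $D$ determines $\cp\OO$ and every $\tau_m$.
\end{lemma}

\begin{proof}
Write $D=\sum_Nd_N(\kappa)t^N$. The expansion of \eqref{DM} in principal minors is
\begin{equation}\label{minors}
d_N=\sum_{A\subset\ZZ,\ \#A=N}(-1)^{\|A\|}\det(M_{jk})_{j,k\in A},\qquad \|A\|=\sum_{j\in A}|j|.
\end{equation}
In particular $2\pi d_1=E_\kappa(1)+O(\kappa^2)$.

The number $E_\kappa(1)$ is the capacity of $\OO$ for the kernel $K_0(\kappa|x-y|)/2\pi$, so its reciprocal is the least energy of a probability measure on $\OO$. Also $K_0(\kappa r)=\log(2/\kappa r)-\gamma+o(1)$, uniformly for bounded $r$, where $\gamma$ is Euler's constant. Thus
\begin{equation}\label{cap}
\frac{2\pi}{E_\kappa(1)}=\log\frac2\kappa-\gamma-\log\cp\OO+o(1),
\end{equation}
and $d_1$ determines the capacity, as in \cite{CD}.

By \eqref{cap}, $E_0(1)=0$. Hence $E_0(h-c)=E_0(h)$ for constants $c$, and
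\[
E_0(h)\le\min_{c\in\CC}E_\kappa(h-c)\le E_\kappa(h).
\]
The form in the middle is the Schur complement of $E_\kappa$ with respect to the constants, and it converges to $E_0$. So the $E_\kappa$-Gram determinant of the first $m+1$ of the functions $1,z,\bar z,z^2,\dots$ is $E_\kappa(1)(\tau_m+o(1))$.

Take $N=m+1$ in \eqref{minors}. The least value of $\|A\|$ is $n_0=\lfloor N^2/4\rfloor$. If $N=2n+1$, it is attained only at $\{-n,\dots,n\}$. If $N=2n$, it is attained only at $\{1-n,\dots,n\}$ and its negative, and these two minors are equal by complex conjugation. By Hadamard's inequality and \eqref{Mbound}, all other sets together contribute $O(\kappa^{2n_0+2})$. Therefore
\[
d_{m+1}=C_m\kappa^{2n_0}\big(E_\kappa(1)(\tau_m+o(1))+O(\kappa^2)\big)
\]
with a universal constant $C_m\ne0$. Since $\kappa^2=o(E_\kappa(1))$, we conclude that $\kappa^{-2n_0}d_{m+1}/d_1\to2\pi C_m\tau_m$.
\end{proof}

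\subsection{Computation of the Gram determinants}
For a harmonic polynomial $h$, let $u_h$ be the variational solution of the Dirichlet problem on $\Omega\cup\{\infty\}$ with data $h$, extended by $h$ on $\OO$. Equivalently, $u_h$ is harmonic in $\Omega$ and bounded at infinity, and $U_h=h-u_h$ belongs to $H^1_0(\Omega)$ after being cut off near infinity. A point has zero capacity, so $E_0(h,g)=\int_{\RR^2}\nabla u_h\cdot\nabla\bar u_g$.

Write $u_g=g-U_g$ and apply Green's formula on a disc of radius $r$. The integral over the disc equals $\oint(u_h\pa_\nu\bar g-\bar U_g\pa_\nu u_h)$. Since $\oint u_h\pa_\nu\bar u_g=O(1/r)$, we get
\begin{equation}\label{E0}
E_0(h,g)=\oint\big(u_h\,\pa_\nu\bar U_g-\bar U_g\,\pa_\nu u_h\big).
\end{equation}
This integral is conformally invariant and does not depend on the contour enclosing $\OO$.

\begin{lemma}\label{gram}
If $\OO$ is connected and has capacity one, then $G_m$ is the $E_0$-Gram matrix of the functions $F_j/\sqrt{4\pi j}$, $j\le p$, and $\bar F_k/\sqrt{4\pi k}$, $k\le q$. Consequently $\tau_m=(4\pi)^mp!\,q!\,\Gamma_m$.
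\end{lemma}

\begin{proof}
Let $w=\psi^{-1}(z)$. The function $w^j-\bar w^{-j}$ tends to zero at $\pa\Omega$ and has finite Dirichlet integral on bounded parts of $\Omega$. By \eqref{faber} it differs from $F_j$ by a bounded harmonic function. Hence
\begin{equation}\label{uF}
U_{F_j}=w^j-\bar w^{-j},\qquad u_{F_j}=\bar w^{-j}+j\sum_kc_{jk}w^{-k}.
\end{equation}
Evaluating \eqref{E0} on a circle $|w|=r$ gives
\[
E_0(F_j,F_k)=4\pi j\,\delta_{jk},\qquad E_0(F_j,\bar F_k)=4\pi jk\,c_{jk}.
\]
The formula for $\tau_m$ follows because $F_j$ is monic and constants are null for $E_0$.
\end{proof}

\begin{lemma}\label{conn}
An obstacle of capacity one with $\tau_1=4\pi$ is connected.
\end{lemma}

\begin{proof}
Translate so that $0\in\OO$, which does not change $\tau_1$. Let $\Omega^I\subset\CC$ be the image of $\Omega\cup\{\infty\}$ under $\zeta=1/z$. Near $\zeta=0$,
\[
u_z=u_z(\infty)+\alpha\bar\zeta+\beta\zeta+O(|\zeta|^2),
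\]
and \eqref{E0} gives $\tau_1=4\pi\alpha$. So $\alpha=1$.

We identify $\alpha$ with a value of the Bergman kernel $\mathcal K$ of $\Omega^I$; this is a form of Schiffer's classical formula. Take $\chi\in C_c^\infty(\Omega^I)$ equal to one near $0$. Then $u_z=(1-\chi)/\zeta+v$, where $v$ is a limit of test functions on $\Omega^I$ in the Dirichlet norm. For holomorphic $g\in L^2(\Omega^I)$ it follows that
\[
\int_{\Omega^I}g\,\pa_{\bar\zeta}u_z=-\int\frac{\pa_{\bar\zeta}(\chi g)}{\zeta}=\pi g(0).
\]
The function $\pa_{\bar\zeta}u_z$ is antiholomorphic and square integrable, so it equals $\pi\overline{\mathcal K(\zeta,0)}$. Thus $\pi\mathcal K(0,0)=\alpha=1$.

Write the Green function of $\Omega^I$ with pole at $0$ as $-\log|\zeta|-\log c+o(1)$. Then $c=\cp\OO=1$. Suita's conjecture states that $\pi\mathcal K(0,0)\ge c^2$, with equality only if the domain is conformally equivalent to $\mathbb D\setminus P$, where $P$ is a relatively closed polar subset of the unit disc $\mathbb D$. The inequality was proved in \cite{Bl} and the equality statement in \cite{GZ}.

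We therefore have a conformal map $f:\mathbb D\setminus P\to\Omega\cup\{\infty\}$. If $f(a)\ne\infty$, then $1/(f-f(a))$ is bounded away from $a$, so $f$ extends meromorphically across $P$. The extension is injective, because it is open and $f(P)$ has zero area. The complement of $f(\mathbb D)$ is a connected compact set which differs from $\OO$ by the polar set $f(P)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{inv}]
By Lemmas~\ref{sheets} and~\ref{low}, an obstacle isophasal with $\OO$ has capacity one and the same numbers $\tau_m$. By Lemma~\ref{gram} applied to $\OO$, we have $\tau_1=4\pi$. So the obstacle is connected by Lemma~\ref{conn}, and Lemma~\ref{gram} now applies to it too.
\end{proof}

\section{Regularity and compactness of isophasal sets}

Let $\OO$ be connected and of capacity one. By Theorem~\ref{inv}, its isophasal class modulo translations is a subset $\Iso(\OO)$ of $\Sigma_0$.

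For $\sigma>3/2$ we say that $\OO$ is \emph{of class $H^\sigma$} if $\sum k^{2\sigma}|b_k|^2<\infty$ and the resulting $C^1$ extension of $\psi$ to $\{|w|\ge1\}$ is injective with nonvanishing derivative. By the Kellogg--Warschawski theorem, this holds for all $\sigma$ exactly when $\OO$ is a smooth closed Jordan domain.

\begin{thm}\label{compact}
Let $\OO$ be a connected obstacle of capacity one.
\begin{enumerate}
\item[(i)] $\Iso(\OO)$ is compact under locally uniform convergence.
\item[(ii)] If $\pa\OO$ is a Weil--Petersson curve, then so is the boundary of every isophasal obstacle, with the same Loewner energy. The set $\Iso(\OO)$ is compact in the Weil--Petersson topology, that is, the Schwarzian derivatives of its members form a compact subset of $L^2(\{|w|>1\},(|w|^2-1)^2dA)$.
\item[(iii)] If $\OO$ is of class $H^\sigma$, $\sigma>3/2$, then so is every isophasal obstacle, and $\Iso(\OO)$ is compact in the norm of $H^\sigma(S^1)$. Its members are uniformly bi-Lipschitz on $\{|w|\ge1\}$.
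\item[(iv)] If $\pa\OO$ is an analytic Jordan curve, then there is $\rho<1$ such that every member of $\Iso(\OO)$ extends univalently to $\{|w|>\rho\}$. The set $\Iso(\OO)$ is compact under locally uniform convergence there.
\end{enumerate}
\end{thm}

\subsection{Isophasal classes are closed}
To prove (i), it suffices to show that $D(\kappa,t)$ is continuous on $\Sigma_0$ for $0<\kappa\le1$. Lemma~\ref{sheets} and analytic continuation then show that $\Iso(\OO)$ is closed. By \eqref{Mbound} and $|M_{jk}|^2\le M_{jj}M_{kk}$, entrywise convergence of $M$ implies convergence in trace norm. So, by \eqref{wronsk}, we need only show the following: for a real entire solution $f$ of $\Delta f=\kappa^2f$, the minimizer in \eqref{min} depends continuously on $\psi$, in $C^1$ near $|z|=3$.

Let $\psi_i\to\psi$, with minimizers $u_i$ and $u$. Every boundary point of a simply connected domain is regular for the Dirichlet problem, so $f-u_i$ tends to zero at $\pa\Omega_i$. By the maximum principle, $|u_i|\le C$ on $\Omega_i$ and $|u_i|\le CK_0(\kappa|z|)$ for $|z|\ge3$. Since $|f-u_i|$ is subharmonic on $\Omega_i$,
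\[
|(f-u_i)(\psi_i(w))|\le C\log|w|,\qquad 1<|w|\le2 .
\]
The constants do not depend on $i$. Each compact subset of $\Omega$ lies in $\Omega_i$ for large $i$, so by interior estimates the $u_i$ are precompact in $C^\infty(\Omega)$. Any limit solves the equation, decays at infinity, and tends to $f$ at $\pa\Omega$. By the maximum principle it equals $u$. This proves (i).

\subsection{The tail estimate}
Put
\[
T_n=\sum_{\max(j,k)>n}jk\,|c_{jk}|^2,\qquad \Gamma_\infty=\inf_n\Gamma_{2n}.
\]

\begin{lemma}\label{tail}
The boundary of $\OO$ is a Weil--Petersson curve if and only if $\Gamma_\infty>0$. In that case $\Gamma_\infty=\det(I-B^*B)$, and
\begin{equation}\label{tails}
T_n\le\log\frac{\Gamma_{2n}}{\Gamma_\infty}\le\frac{T_n}{\Gamma_\infty},\qquad n\ge0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $s_i(\cdot)$ denote singular values in decreasing order. The numbers $s_i(B_n)$ lie in $[0,1]$ and increase with $n$, and $\Gamma_{2n}=\prod_i(1-s_i(B_n)^2)$. Hence
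\[
\|B_n\|_\HS^2\le-\log\Gamma_{2n},\qquad 1-\|B_n\|^2\ge\Gamma_{2n}.
\]
If $\Gamma_\infty>0$, it follows that $B$ is Hilbert--Schmidt and $1-\|B\|^2\ge\Gamma_\infty$. Conversely, if $B$ is a Hilbert--Schmidt strict contraction, then $B_n\to B$ in Hilbert--Schmidt norm and $\Gamma_{2n}\downarrow\det(I-B^*B)>0$.

For $0\le a\le b\le\|B\|^2$ we have
\[
b-a\le\log\frac{1-a}{1-b}\le\frac{b-a}{\Gamma_\infty}.
\]
Take $a=s_i(B_n)^2$ and $b=s_i(B)^2$, and sum over $i$. Since $\|B\|_\HS^2-\|B_n\|_\HS^2=T_n$, this gives \eqref{tails}.
\end{proof}

The middle term of \eqref{tails} is an isophasal invariant. So, if $\Gamma_\infty>0$ and a tilde refers to any member of $\Iso(\OO)$,
\begin{equation}\label{compare}
\tilde T_n\le T_n/\Gamma_\infty,\qquad n\ge0 .
\end{equation}
For a nondecreasing sequence $\omega$ with $\omega(0)=0$,
\[
\sum_{j,k}\omega(\max(j,k))\,jk|c_{jk}|^2=\sum_{n\ge0}\big(\omega(n+1)-\omega(n)\big)T_n .
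\]
Thus \eqref{compare} implies, for all $\epsilon\ge0$ and $N\ge0$,
\begin{equation}\label{weighted}
\sum_{\max(j,k)>N}\max(j,k)^\epsilon jk|\tilde c_{jk}|^2\le\frac1{\Gamma_\infty}\sum_{\max(j,k)>N}\max(j,k)^\epsilon jk|c_{jk}|^2 .
\end{equation}
This controls the tails as well as the norms, which is why no derivatives are lost.

\subsection{Proof of Theorem~\ref{compact}}
Part (i) is already proved. In (ii), the first assertion follows from Theorem~\ref{inv} and Lemma~\ref{tail}. Each $c_{jk}$ is continuous on $\Sigma_0$, so by (i) and \eqref{compare} the Grunsky matrices form a compact set in Hilbert--Schmidt norm. The Schwarzian derivative of $\psi$ is $\sum_m\beta_mw^{-m-2}$, where
\[
\beta_m=-6\sum_{j+k=m}jk\,c_{jk},\qquad |\beta_m|^2\le6m^3\sum_{j+k=m}|B_{jk}|^2 .
\]
Its squared norm in the space in (ii) is comparable to $\sum m^{-3}|\beta_m|^2$. So it is a bounded linear function of $B$, and (ii) follows.

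For (iii), put $\epsilon=2\sigma-3>0$. Let $\cA$ be the Hilbert space of series $a=\sum_{j,k\ge0}a_{jk}x^jy^k$ with
\[
\|a\|^2=\sum_{j,k}(1+j)(1+k)(1+j+k)^\epsilon|a_{jk}|^2<\infty .
\]

\begin{lemma}\label{algebra}
With an equivalent norm, $\cA$ is a Banach algebra of continuous functions on the closed bidisc. An element of $\cA$ with no zero there is invertible.
\end{lemma}

The proof is in the appendix. With $x=1/w$ and $y=1/v$, write \eqref{Q} as $Q=e^{-c}$. The middle expression in \eqref{Q} shows that
\begin{equation}\label{equiv}
\|1-Q\|^2\asymp\sum_m m^{3+\epsilon}|b_m|^2=\sum_m m^{2\sigma}|b_m|^2,
\end{equation}
and likewise for differences of two such series.

Suppose that $\OO$ is of class $H^\sigma$. Then $Q$ belongs to $\cA$ and has no zero on the closed bidisc. So $Q(tx,ty)$, $0\le t\le1$, is a continuous path of invertible elements from $1$ to $Q$. In a commutative Banach algebra the identity component of the invertible group consists of exponentials, so $c\in\cA$. In particular $B$ is Hilbert--Schmidt. Also $\|B\|<1$, since a $C^1$ Jordan curve is a quasicircle. Hence $\Gamma_\infty>0$.

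By (i) and \eqref{weighted}, the series $\tilde c$ of the members of $\Iso(\OO)$ form a compact subset of $\cA$. The same is then true of $\tilde Q=e^{-\tilde c}$, and \eqref{equiv} gives compactness in $H^\sigma$. The $\tilde c$ are uniformly bounded on the closed bidisc, so
\[
C^{-1}\le\Big|\frac{\tilde\psi(w)-\tilde\psi(v)}{w-v}\Big|\le C,\qquad |w|,|v|\ge1 .
\]
This gives the bi-Lipschitz bound and shows that every member is of class $H^\sigma$.

In (iv), $\psi$ extends univalently across the unit circle. Hence $\Gamma_\infty>0$ and $T_n\le C\rho^{4n}$ for some $\rho<1$. By \eqref{compare},
\[
|\tilde c_{jk}|\le C\rho^{2\max(j,k)}\le C\rho^{j+k}.
\]
So $\tilde\psi$ and $\tilde c$ converge for $|w|,|v|>\rho$, with locally uniform bounds over the class, and \eqref{Q} shows that $\tilde\psi$ is univalent there. Compactness follows from (i) and Montel's theorem. \qed

\begin{rem}
The proof gives an explicit criterion. By \eqref{tails} and summation by parts, a connected obstacle is of class $H^\sigma$ if and only if all $\Gamma_{2n}$ are positive and
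\[
\sum_{n\ge1}n^{2\sigma-3}\log\frac{\Gamma_{2n-2}}{\Gamma_{2n}}<\infty .
\]
\end{rem}

\section{Symmetric obstacles}

\subsection{One axis of symmetry}
Rotations and reflections act on $\Sigma_0$ by $b_k\mapsto e^{i(k+1)\alpha}b_k$ and $b_k\mapsto\bar b_k$. We give the space $\Sigma_0/O(2)$ of congruence classes the quotient topology. The next theorem holds a fortiori for any stronger topology.

\begin{thm}\label{rigid}
In the isophasal class of a connected obstacle, the congruence classes of obstacles with an axis of symmetry form a totally disconnected set. In particular, in a continuous one-parameter family of isophasal connected obstacles, each with an axis of symmetry, all members are congruent.
\end{thm}

The proof rests on a lemma which needs no symmetry.

\begin{lemma}\label{circle}
Fix $m\ge1$ and $b_1,\dots,b_{m-1}$. For the members of $\Iso(\OO)$ with these initial coefficients, the values of $b_m$ lie on a circle, possibly of radius zero.
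\end{lemma}

\begin{proof}
Let $p,q$ be the block sizes of $G_{m+1}$, so that $p+q=m+1$. Every entry of $B_{p\times q}$ is determined by $b_1,\dots,b_{m-1}$ except the corner entry, which is $\sqrt{pq}\,b_m$ plus a quantity so determined. Deleting the rows and columns of $F_p$ and $\bar F_q$ from $G_{m+1}$ leaves $G_{m-1}$. If $\Gamma_{m-1}\ne0$, taking the Schur complement gives
\[
\Gamma_{m+1}=\Gamma_{m-1}\big(\alpha-pq\,|b_m-\beta|^2\big),
\]
where $\alpha$ and $\beta$ depend only on $b_1,\dots,b_{m-1}$. By Theorem~\ref{inv}, this confines $b_m$ to a circle.

Suppose instead that $\Gamma_{m-1}=0$. By Lemma~\ref{gram}, a null vector of $G_{m-1}$ gives a nontrivial combination $h=\sum x_jF_j+\sum y_j\bar F_j$ with $E_0(h)=0$. The same coefficients and the same polynomials serve for all the maps under consideration. Now $u_h$ is constant, and by \eqref{uF} it vanishes at infinity. Its holomorphic part is therefore zero:
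\[
P(\psi(w))=\sum x_jw^j-\sum y_jw^{-j},\qquad P=\sum x_jF_j .
\]
The $x_j$ cannot all vanish, since the $y_j$ would then vanish too. So $P$ has degree $d\ge1$. If $\psi$ and $\tilde\psi$ both satisfy this equation, then near infinity
\[
0=P(\psi)-P(\tilde\psi)=(\psi-\tilde\psi)\big(d\,x_dw^{d-1}+O(w^{d-2})\big).
\]
Hence $\psi=\tilde\psi$, and there is at most one value of $b_m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{rigid}]
Scale so that the capacity is one. An obstacle with an axis of symmetry is congruent to one for which all $b_k$ are real. A circle meets the real axis at most twice. So, by Lemma~\ref{circle} and induction, $(b_1,\dots,b_m)$ takes at most $2^m$ values on the real members of $\Iso(\OO)$.

The truncation maps $\Sigma_0/O(2)\to\CC^m/O(2)$ are continuous maps to Hausdorff spaces. They take finitely many values on the set in the theorem, so they are constant on its connected subsets. Together they separate points, because $O(2)$ is compact.
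\end{proof}

\subsection{Two axes of symmetry}
We now consider obstacles $\{re^{i\theta}:0\le r\le\varrho(\theta)\}$, and call $\varrho$ the radial function.

\begin{thm}\label{unique}
Let $\OO_0$ and $\OO_1$ be isophasal obstacles with smooth, positive, $\pi$-periodic radial functions $\varrho_0$ and $\varrho_1$. Suppose that, for each $r>0$, one of the sets $\OO_i\cap\{|z|=r\}$ contains the other; which one may depend on $r$. Then $\OO_0=\OO_1$.

In particular, the scattering phase is injective on the class of obstacles whose radial function is smooth, positive, even, $\pi$-periodic and nonincreasing on $[0,\pi/2]$.
\end{thm}

The second statement follows from the first. In that class each set $\{\theta:\varrho(\theta)\ge r\}$ is empty or has the form $\{\operatorname{dist}(\theta,\pi\ZZ)\le\Theta\}$, and such sets are nested.

To prove the first statement we reduce it to an equation of Volterra type. For a centrally symmetric obstacle, the matrices $\Pi$ and $M\ge0$ in \eqref{DM} commute. So $\tr M$ is the sum of the absolute values of the eigenvalues of $\Pi M$, and by Lemma~\ref{sheets} it is the same for $\OO_0$ and $\OO_1$. Expanding $e^{\kappa x\cdot\omega}$ in the $e_n$, we see that
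\begin{equation}\label{back}
\int_{S^1}E_\kappa(e^{\kappa x\cdot\omega})\,d\omega=4\pi^2\tr M
\end{equation}
is also the same for the two obstacles, for every $\kappa>0$.

Let $\OO_t$ have radial function $\varrho_t=(1-t)\varrho_0+t\varrho_1$ and outward normal $\nu$. For $\re\kappa>0$, let $u$ be the $H^1$ solution of $\Delta u=\kappa^2u$ outside $\OO_t$ with boundary values $e^{\kappa x\cdot\omega}$. Put $U=e^{\kappa x\cdot\omega}-u$ and
\[
W(t,\theta,\kappa)=\int_{S^1}\big(\pa_\nu U(x)\big)^2d\omega,\qquad x=\varrho_t(\theta)e^{i\theta}.
\]
This is holomorphic in $\kappa$.

If $v$ is the normal velocity of $\pa\OO_t$, then $\dot u=\pa_tu$ is the decaying solution with boundary values $v\,\pa_\nu U$. The integral $\oint(\dot u\,\pa_\nu u-u\,\pa_\nu\dot u)$ vanishes. So, for $\kappa>0$, differentiating \eqref{wronsk} gives Hadamard's formula
\[
\frac d{dt}E_\kappa(e^{\kappa x\cdot\omega})=\oint\big(\dot u\,\pa_\nu U-U\pa_\nu\dot u\big)=\int_{\pa\OO_t}(\pa_\nu U)^2\,v\,d\ell .
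\]
Here $v\,d\ell=(\varrho_1-\varrho_0)\varrho_t\,d\theta$. Integrate in $\omega$ and $t$, use \eqref{back}, and continue analytically. We obtain
\begin{equation}\label{identity}
\int_0^{2\pi}\!\!\int_0^1(\varrho_1-\varrho_0)\,\varrho_t\,W(t,\theta,\kappa)\,dt\,d\theta=0,\qquad \re\kappa>0 .
\end{equation}

\begin{lemma}\label{optics}
There are a smooth function $a(t,\theta)>0$ and a constant $\eta>0$ such that
\[
W(t,\theta,\kappa)=\kappa^{3/2}e^{2\kappa\varrho_t(\theta)}\big(a(t,\theta)+O(|\kappa|^{-1})\big),
\]
uniformly in $t$, $\theta$ and in the region $\re\kappa\ge1$, $|\kappa|\le e^{\eta\re\kappa}$.
\end{lemma}

The proof is in the appendix.

\begin{proof}[Proof of Theorem~\ref{unique}]
Where $\varrho_1(\theta)\ne\varrho_0(\theta)$, use $r=\varrho_t(\theta)$ in place of $t$ in \eqref{identity}. Let $\Xi(r,\theta)$ be the indicator function of $\OO_1$ minus that of $\OO_0$, and put
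\[
g(r)=\int_0^{2\pi}\Xi(r,\theta)\,r\,a(t(r,\theta),\theta)\,d\theta .
\]
For fixed $\theta$, the integrand is a smooth function of $t\in[0,1]$ on one interval of $r$ and is zero elsewhere. Its total variation in $r$ is bounded uniformly in $\theta$. So $g$ has bounded variation and compact support. By hypothesis $\Xi(r,\cdot)$ does not change sign, and hence
\begin{equation}\label{sign}
\int_0^{2\pi}|\Xi(r,\theta)|\,d\theta\le C|g(r)| .
\end{equation}
It therefore suffices to show that $g=0$ almost everywhere.

Suppose not, and let $r_0$ be the largest point of the essential support of $g$. For $\kappa=k+i\lambda$, $k\ge1$, put
\[
\hat g(\kappa)=\int g(r)e^{2\kappa(r-r_0)}dr,\qquad N(k)^2=\int g(r)^2e^{4k(r-r_0)}dr .
\]
Integration by parts gives $|\hat g(\kappa)|\le C/|\kappa|$. When $|\kappa|\le e^{\eta k}$, we get from \eqref{identity}, Lemma~\ref{optics} and \eqref{sign} the better bound
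\[
|\hat g(\kappa)|\le\frac C{|\kappa|}\int|g(r)|e^{2k(r-r_0)}dr\le\frac{CN(k)}{|\kappa|}.
\]
By Plancherel's theorem, for large $k$,
\[
\pi N(k)^2=\int_\RR|\hat g(k+i\lambda)|^2d\lambda\le\frac CkN(k)^2+Ce^{-\eta k}.
\]
Thus $N(k)^2\le Ce^{-\eta k}$ for large $k$. But
\[
N(k)^2\ge e^{-\eta k/2}\int_{r_0-\eta/8}^{r_0}g^2\,dr,
\]
and the last integral is positive by the choice of $r_0$. This is a contradiction.
\end{proof}

\section{Appendix}

\subsection{Proof of Lemma~\ref{algebra}}
For $n=(n_1,n_2)$ put $|n|=n_1+n_2$ and $m(n)=(1+n_1)(1+n_2)(1+|n|)^\epsilon$. Since $\sum1/m(n)<\infty$, the space $\cA$ embeds continuously in the space of absolutely convergent power series on the closed bidisc.

By the Cauchy--Schwarz inequality, multiplication is bounded on $\cA$ provided that
\[
\sup_n\sum_{p+q=n}\frac{m(n)}{m(p)m(q)}<\infty .
\]
By symmetry we need only sum over $|p|\ge|q|$, where $1+|n|\le2(1+|p|)$. This part of the sum is at most
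\[
2^\epsilon\prod_{i=1}^2\ \sum_{p_i+q_i=n_i}\Big(\frac1{1+p_i}+\frac1{1+q_i}\Big)(1+q_i)^{-\epsilon/2}
\le2^\epsilon\Big(3\sum_{l\ge1}l^{-1-\epsilon/2}\Big)^2 .
\]
So $\cA$ is a Banach algebra.

Polynomials are dense in $\cA$, and $x$ and $y$ have spectral radius one. Hence every character is evaluation at a point of the closed bidisc, and the last assertion follows from Gelfand's theorem. \qed

\subsection{Proof of Lemma~\ref{optics}}
This is geometrical optics, as used for real frequencies by Majda \cite{Ma}. When $\re\kappa$ is large, a weighted energy estimate disposes of glancing and multiply reflected rays. Write $k=\re\kappa\ge1$, let $\Omega$ be the exterior of $\OO_t$, and fix $x\in\pa\Omega$. All constants are uniform in $t$, $x$ and $\omega$.

\emph{Step 1: a pointwise estimate.} Suppose that $v\in H^1_0(\Omega)$ and $(\kappa^2-\Delta)v=f$, where $f$ is supported in a fixed disc and $|f(y)|\le Ae^{k|y-x|}$. We claim that
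\begin{equation}\label{agmon}
|\nabla v(x)|\le C|\kappa|A .
\end{equation}
Let $\phi=e^{-(k-1)|y-x|}$. Multiply the equation by $\bar\kappa\phi^2\bar v$, integrate, and take real parts. In $L^2(\Omega)$ norms,
\[
k\big(\|\phi\nabla v\|^2+|\kappa|^2\|\phi v\|^2\big)\le2(k-1)|\kappa|\,\|\phi v\|\,\|\phi\nabla v\|+|\kappa|\,\|\phi v\|\,\|\phi f\| .
\]
Hence $|\kappa|\,\|\phi v\|\le\|\phi f\|\le CA$. Within distance $1/|\kappa|$ of $x$ we have $\phi\ge1/e$ and $|f|\le eA$. The boundary elliptic estimate on that scale gives
\[
|\nabla v(x)|\le C\big(|\kappa|^2\|\phi v\|+|\kappa|^{-1}A\big),
\]
which proves \eqref{agmon}.

Apply this to $v=U-(1-\chi_0)e^{\kappa y\cdot\omega}$, where $\chi_0\in C_c^\infty$ equals one near all the $\OO_t$. We get, for every $\omega$,
\begin{equation}\label{crude}
|\pa_\nu U(x)|\le C|\kappa|^2e^{kx\cdot\omega}.
\end{equation}

\emph{Step 2: directions near $x/|x|$.} Choose $\vartheta_0\in(0,\pi/2)$ with $\tan\vartheta_0\cdot\sup|\varrho_t'/\varrho_t|<1$. Suppose that the angle between $\omega$ and $x$ is at most $\vartheta_0$. Then $\omega\cdot\nu(x)\ge c>0$. Moreover $|y|/\varrho_t(\arg y)$ increases strictly along the ray from $x$ in the direction $\omega$, so this ray meets $\OO_t$ only at $x$.

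On a small disc $|y-x|<3\delta$, solve the noncharacteristic problem
\[
|\nabla\varphi|=1,\qquad \varphi=y\cdot\omega\ \text{ and }\ \pa_\nu\varphi=-\omega\cdot\nu\ \text{ on }\pa\Omega .
\]
Solving the first three transport equations gives $\alpha=\alpha_0+\kappa^{-1}\alpha_1+\kappa^{-2}\alpha_2$ with
\[
\alpha=1\text{ on }\pa\Omega,\qquad (\kappa^2-\Delta)(\alpha e^{\kappa\varphi})=O(|\kappa|^{-2})e^{k\varphi}.
\]
The functions $\varphi$ and $\alpha_j$ are smooth in $\omega$ as well as in $y$.

Let $\chi$ be a cutoff equal to one for $|y-x|\le\delta$ and supported in $|y-x|\le2\delta$. Let $\chi_1$ be a cutoff equal to one on $\pa\Omega$ and supported in a thin neighbourhood of it. Then
\[
u^a=\chi\,\alpha e^{\kappa\varphi}+(1-\chi)\chi_1e^{\kappa y\cdot\omega}
\]
has the same boundary values as $u$. Put $\Lambda(y)=x\cdot\omega+|y-x|$. If first $\delta$, and then the support of $\chi_1$, are taken small enough, there is $\eta_1>0$ such that the following hold.
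\begin{itemize}
\item $\varphi\le\Lambda$ on the disc, because $|\nabla\varphi|=1$.
\item $\varphi\le\Lambda-\eta_1$ on $\overline\Omega\cap\{\delta\le|y-x|\le2\delta\}$. Indeed, there the unit vector along $y-x$ has normal component at least $-C\delta$, while the unit vector $\nabla\varphi(x)$ has normal component at most $-c$.
\item $y\cdot\omega\le\Lambda-\eta_1$ on the support of $(1-\chi)\chi_1$. This follows by compactness, because $y\cdot\omega=\Lambda(y)$ only on the ray considered above.
\end{itemize}
Therefore, on $\Omega$,
\[
|(\kappa^2-\Delta)u^a|\le C\big(|\kappa|^{-2}+|\kappa|e^{-\eta_1k}\big)e^{k\Lambda}.
\]
Apply \eqref{agmon} to $u-u^a$. For $|\kappa|\le e^{\eta_1k/3}$ it gives
\begin{equation}\label{wkb}
\pa_\nu U(x)=e^{\kappa x\cdot\omega}\big(2\kappa\,\omega\cdot\nu-\pa_\nu\alpha_0(x)+O(|\kappa|^{-1})\big).
\end{equation}

\emph{Step 3: integration in $\omega$.} Let $\vartheta$ be the signed angle from $x$ to $\omega$. Split the integral defining $W$ with a smooth cutoff equal to one for $|\vartheta|\le\vartheta_0/2$ and supported in $|\vartheta|<\vartheta_0$.

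By \eqref{crude}, the outer part is $O(|\kappa|^4e^{-\eta_2k})e^{2k|x|}$ for some $\eta_2>0$. This is $O(1)e^{2k|x|}$ when $|\kappa|\le e^{\eta_2k/4}$.

In the inner part, square \eqref{wkb} and substitute $\xi=2\sin(\vartheta/2)$, so that $2x\cdot\omega=2|x|-|x|\xi^2$. The remainder in \eqref{wkb} contributes $O(1)e^{2k|x|}$. To the other terms we apply the Gaussian formula
\[
\int b(\xi)e^{-\kappa|x|\xi^2}d\xi=\Big(\frac\pi{\kappa|x|}\Big)^{1/2}\big(b(0)+O(|\kappa|^{-1})\big),
\]
which holds for $b\in C_c^\infty$, uniformly in $\re\kappa\ge1$. The lemma follows with $\eta=\min(\eta_1/3,\eta_2/4)$ and
\[
a=4\sqrt\pi\,|x|^{-5/2}(x\cdot\nu)^2>0 .
\]
\qed

\end{document}
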